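# Deterministic Auctions Are Provably Hard to Approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller has many items and $n$ independent bidders, each with an explicit list of possible valuations. We ask how well she can compute the revenue, or the trade-off between revenue and welfare, that deterministic truthful auctions can achieve. For additive bidders we show that it is NEXP-hard to approximate the optimum of "revenue $+\,\lambda\cdot$welfare" within some constant factor, for every fixed $\lambda\ge0$. So no polynomial-time approximation scheme exists, and this needs no complexity assumption. For general valuations we locate the threshold up to a constant: approximating revenue within $\frac1{50}\log n$ is NEXP-hard, while an NP oracle suffices for $O(\log n)$. Unless NEXP = MA, near-optimal deterministic auctions do not even have polynomial-size circuits. The main tool is a new probabilistic proof system whose checks are the bidders' incentive constraints. It stays sound when the seller discards all but $n^\delta$ of the bidders, choosing them after she sees the bids.

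## 1 Introduction

Auction theory gives the seller of one item two benchmarks: Vickrey's auction for welfare and Myerson's [Mye81] for revenue. Both are deterministic, both make honest bidding a dominant strategy, and both take a few lines to describe. Diakonikolas, Papadimitriou, Pierrakos and Singer [DPPS12] found that the deterministic auctions between these two are harder to compute. Reaching a given point of the revenue/welfare trade-off is NP-hard, although it is easy with randomization.

They also identified a more basic obstacle. An auction for $n$ bidders is a table with one entry per bid profile, so it is exponentially larger than the priors that define the problem. They observed that problems of this kind had not been characterized computationally, and they conjectured that theirs becomes PSPACE-complete and inapproximable as $n$ grows. NP-hardness does not address this obstacle, since it allows good auctions that are hard to find but have short descriptions. *Is the exponential size of an auction a real source of difficulty, even if we accept a constant-factor loss?* We answer this question for auctions of many items.

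The natural way around the table is to use a few standard formats, such as posted menus or VCG with a fee for each winner. This works up to a logarithmic factor.

**Proposition 1.** *For independent bidders with general valuations, there are $O(\log n)$ deterministic truthful auctions, each running in polynomial time with an NP oracle, one of which earns an $\Omega(1/\log n)$ fraction of the optimal deterministic revenue. That revenue can be approximated within $O(\log n)$ in randomized polynomial time with an NP oracle.*

The proof uses familiar ideas and is in Appendix A.

### 1.1 Our results

*Improving Proposition 1 by more than a constant factor is NEXP-hard (Theorem 2).* It is even NEXP-hard to tell apart two very different trade-offs. In the first, some auction maximizes welfare and collects half of it as revenue. In the second, every auction, however inefficient, collects only an $O(1/\log n)$ fraction of that amount.

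*For additive bidders, a constant-factor gap is still NEXP-hard (Theorem 3).* This holds for revenue and for every fixed slope of the trade-off. By comparison, in the same input model the revenue-optimal randomized Bayesian incentive compatible auction is computable exactly in polynomial time [CDW12].

These results have two consequences that NP-hardness does not give (Corollary 1). The lower bound on running time is unconditional. Moreover, unless NEXP = MA, no amount of preprocessing can compress a near-optimal auction into a small circuit.

Both reductions start from a game in which each bidder checks one direction of an exponentially large table (Theorem 1). Existing proof systems for NEXP also use such checks, but they need every direction. A seller can ignore any one bidder at the cost of a $1/n$ share of the revenue, and she can ignore different bidders at different profiles. Our game tolerates this.

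The reductions use polynomially many items, so they do not bear on the single-item conjectures of [DPPS12].

### 1.2 Related work

Deterministic mechanism design with a fixed number of agents is NP-complete [CS02]. For one item and three correlated bidders, the optimal deterministic revenue is APX-hard [PP11, CKK16], while the randomized optimum is a linear program [DFK11]. Strong conditional inapproximability is known for a single unit-demand bidder [Bri08] and a single submodular bidder [CDW13]. The factors there exceed ours, but the auctions sought have polynomial size. By Proposition 1, such factors cannot be NEXP-hard unless NEXP collapses to the polynomial hierarchy.

Exact revenue maximization is #P-hard for one additive buyer with independent item values, with or without randomization [DDT14, CMPY18]. The closest result for many bidders is that of Liu, Liu and Wang [LLW26]. They prove #P-hardness of the exact randomized dominant-strategy optimum for two items with i.i.d. values. To our knowledge, no unconditional constant-factor inapproximability was known for optimal auctions.

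We borrow several ideas. Peterson and Reif [PR79] connected games of partial information with NEXP. Aggarwal et al. [AFG+05] viewed deterministic auctions as hat-guessing games. The chain of linear polynomials in Section 3 is adapted from Lapidot and Shamir [LS91] and Feige and Lovász [FL92]. Error reduction with weak random sources follows Zuckerman [Zuc96], and encoding disagreement as conflict follows [FGL+96]. Proposition 1 combines a core–tail split [LY13] with logarithmically many variants of VCG [LS05]. What is new is the arrangement of players into blocks and its soundness analysis (Section 3), together with the reductions to auctions.

## 2 Preliminaries

Logarithms are base 2 unless stated otherwise.

### 2.1 Bayesian Mechanism Design

There are finitely many indivisible items and $n$ bidders. Each bidder draws her *type*, independently of the others, from an explicit list with rational probabilities. A type is a monotone valuation on bundles that vanishes on the empty bundle. An *additive* valuation is given by its item values, and a *general* valuation by a Boolean circuit. One bidder's values for different items may be correlated.

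A deterministic auction maps each type profile to disjoint bundles and nonnegative payments. We require ex-post incentive compatibility (IC) and individual rationality (IR). That is, once the other reports are fixed, a bidder faces a *menu* of priced bundles, and each of her types gets a favorite option, with nonnegative utility. From now on, "auction" means such an auction.

Write $\mathrm{Rev}$ and $\mathrm{SW}$ for expected revenue and welfare. Let $\mathrm{OPT}_\lambda$ be the maximum of $\mathrm{Rev}+\lambda\,\mathrm{SW}$ over all auctions. A lottery over auctions cannot exceed this value, so our results also cover universally truthful mechanisms. To *approximate within $\alpha$* is to output a number in $[\mathrm{OPT}_\lambda/\alpha,\mathrm{OPT}_\lambda]$. An $\epsilon$-Pareto set, in the sense of [DPPS12], approximates every $\mathrm{OPT}_\lambda$ within $1+\epsilon$.

Deciding whether given targets are attainable is in NEXP: guess the allocation table and solve a linear program for the payments. The gap problems below are therefore NEXP-complete.

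### 2.2 Proof Systems and Codes

We use four published results.

**Fact 1** [BFL91]. *Every $L\in\mathrm{NEXP}$ has a polynomial-time verifier that, on input $x$, tosses $\kappa$ coins and queries an oracle $\pi:\{0,1\}^\nu\to\{0,1\}$, where $\kappa,\nu=\mathrm{poly}(|x|)$. If $x\in L$, some oracle is always accepted. Otherwise every oracle is accepted with probability at most $1/2$.*

**Fact 2** [GUV09]. *For $\Lambda\ge2\kappa$ there is a polynomial-time map $\mathrm{Ext}:\{0,1\}^\Lambda\times\{0,1\}^{O(\log\Lambda)}\to\{0,1\}^\kappa$ with the following property. If the first argument is uniform on a set of at least $2^{2\kappa}$ strings, and the second is uniform and independent of it, then the output is within statistical distance $1/4$ of uniform.*

**Fact 3** [AGHP92]. *A linear code $E:\{0,1\}^m\to\{0,1\}^N$ of relative distance at least $1/2-\gamma$ can be constructed in time $\mathrm{poly}(m/\gamma)$.*

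We pad shorter messages with zeros, and we may increase $N$ by repetition.

**Fact 4** [BGH+06, Din07]. *There are a constant $\rho\in(0,10^{-3}]$ and a polynomial-time map from Boolean circuits to 3-CNF formulas, on the circuit's inputs and auxiliary variables, with two properties. Every accepted input extends to a satisfying assignment. If an assignment violates less than a $\rho$ fraction of the clauses, its input part is within relative distance $1/30$ of an accepted input.*

## 3 The complexity of line games

We first isolate the combinatorial problem behind both reductions.

**Definition 1.** A *line game* has $n$ players, an alphabet $\Sigma$, and a circuit that declares certain *labels* $z\in\{0,1\}^m$ *valid*. Part of each label is a claimed profile $\tau(z)\in\Sigma^n$. The *view* $w_i(z)$ of player $i$ is the restriction of $z$ to a specified set of positions, which includes those of $\tau_j(z)$ for all $j\ne i$.

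A *strategy* assigns to each $t\in\Sigma^n$ a set $G(t)$ of *served* players and, if $G(t)\neq\emptyset$, a valid label $z(t)$. It must obey two rules:

- **(S1)** If $i\in G(t)$, then $\tau_i(z(t))=t_i$.
- **(S2)** If $t,t'$ differ only in coordinate $i$ and $i\in G(t)\cap G(t')$, then $w_i(z(t))=w_i(z(t'))$.

The *value* of the game is the maximum of $\mathbb E|G(t)|$ over all strategies, for uniform $t$.

An *$i$-line* is a set of profiles obtained by fixing all coordinates except $i$. Rule (S2) reflects the fact that a bidder's menu is constant on her lines.

**Theorem 1.** *Fix $L\in\mathrm{NEXP}$ and $\delta\in(0,1)$. Every sufficiently long $x$ can be mapped in polynomial time to a line game with $n\ge|x|$ players and $|\Sigma|=n^4$. Its value is $n$ if $x\in L$, and at most $n^\delta$ otherwise.*

One block of players will supply the verifier's coins. Other blocks will supply challenges that bind the recorded answers to a single oracle. We run this test on many overlapping choices of blocks at once, arranged so that no strategy can defeat them all.

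### 3.1 The construction

**The verifier.** Let $n$ be a power of two, polynomial in $|x|$ and chosen below. Put $\Sigma=\{0,1\}^{4\log n}$ and $\Lambda=4n\log n$, so that profiles are $\Lambda$-bit strings. We also regard these strings as elements of the field $\mathbb F$ of size $2^\Lambda$. For $U\subseteq[n]$, let $\tau_U$ be $\tau$ with the coordinates outside $U$ set to zero.

On coins $r\in\{0,1\}^\Lambda$, the verifier $V^*$ runs the verifier of Fact 1 on $\mathrm{Ext}(r,e)$ for every seed $e$, and accepts if all runs accept. By padding, it makes exactly $Q=\mathrm{poly}(|x|,n)$ queries. If $x\in L$, some oracle is always accepted. By Fact 2,

$$x\notin L\ \Longrightarrow\ \text{every oracle is accepted by }V^*\text{ on fewer than }2^{2\kappa}\text{ strings }r.\tag{1}$$

**Parameters.** Set
$$M=\lceil4\nu\log_{4/3}\Lambda\rceil,\qquad d_j=1+j(M+1)\quad(j\in[\nu]).$$
Let $P$ be the least power of two above $Md_\nu$, and set
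$$b=2\kappa+1+4\lceil\log(4\nu Q^2)\rceil,\qquad s=8P^2b.$$
Then $s$ is at most a fixed polynomial in $|x|$ and $\log n$. Choose $n\ge |x|$ so that $s+1\le n^\delta$. In particular, $P\le n$ and $\Lambda\ge2\kappa$.

Let $\mathcal H$ be a pairwise independent family of $n^2$ maps $[n]\to\mathbb Z_P$. For instance, take the first $\log P$ bits of the affine maps over the field of size $n$. We call the sets $h^{-1}(c)$ *buckets*.

**Frames.** A *frame* is a triple $(h,c,\ell)\in\mathcal H\times\mathbb Z_P\times[M]$. Its *blocks* are
$$B_0=h^{-1}(c),\qquad B_j=h^{-1}\{c+d_j,\ c+2d_j,\ \dots,\ c+\ell d_j\}\quad(j\in[\nu]).$$
The blocks are disjoint. Indeed, the integers $ad_j$ with $a\in[M]$ lie strictly between $0$ and $P$, and they are distinct because $ad_j\equiv a\pmod{M+1}$.

**Labels.** A label consists of a profile $\tau$ and, for every frame, the following data:

- answer bits $\alpha_1,\dots,\alpha_Q$;
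- polynomials $f_{u,j}\in\mathbb F[X]$ of degree at most one, for $u\in[Q]$ and $j\in[\nu]$;
- an element $o\in\mathbb F$.

In a given frame, write $r=\tau_{B_0}$ and $\xi_j=\tau_{B_j}$. Run $V^*$ on coins $r$ with answers $\alpha_1,\dots,\alpha_Q$, and let $y^u\in\{0,1\}^\nu$ be its $u$-th query. The label is valid if, in every frame, this run accepts and, for all $u$ and all $j<\nu$,

$$f_{u,1}(y^u_1)=\alpha_u,\qquad f_{u,j+1}(y^u_{j+1})=f_{u,j}(\xi_j),\qquad f_{u,\nu}(\xi_\nu)=o.\tag{2}$$

**Views.** The view of player $i$ consists of:

- the claimed symbols of all other players;
- the element $o$ of each frame in which $i\in B_0$;
- the polynomials $f_{1,j},\dots,f_{Q,j}$ of each frame in which $i\in B_j$, $j\ge1$.

There are polynomially many frames, so the game can be built in polynomial time.

**Completeness.** Suppose $x\in L$. Let $\pi$ be an oracle that is always accepted, and let $\hat\pi$ be its multilinear extension over $\mathbb F$. Serve everyone, take $\tau=t$, answer according to $\pi$, and put
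$$f_{u,j}(X)=\hat\pi(\xi_1,\dots,\xi_{j-1},X,y^u_{j+1},\dots,y^u_\nu),\qquad o=\hat\pi(\xi_1,\dots,\xi_\nu).$$
Then (2) holds. The element $o$ does not depend on the coordinates in $B_0$, and $f_{u,j}$ does not depend on those in $B_j$. So (S2) holds and the value is $n$.

### 3.2 Soundness

Suppose a strategy has $\mathbb E|G(t)|>s+1$. We show that $x\in L$, which will prove Theorem 1. The first step finds a set of profiles in which every served player can change her symbol.

**Lemma 1.** *There are $h\in\mathcal H$ and a nonempty $A\subseteq\Sigma^n$ such that every $t\in A$ has two properties:*

1. *Each bucket of $h$ contains at least $b$ players of $G(t)$.*
2. *For each $i\in G(t)$, the $i$-line through $t$ contains another $t'\in A$ with $i\in G(t')$.*

*Proof.* More than a $1/n$ fraction of the profiles have $|G(t)|\ge s$. Fix such a profile and choose $h$ at random. By Chebyshev's inequality, a given bucket receives fewer than $|G(t)|/2P$ served players with probability at most $4P/s$. Since $4P^2/s<1$ and $s/2P\ge b$, some $h$ gives property 1.

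Hence a single $h$ gives property 1 on a set $A$ of more than $|\Sigma|^n/n^3$ profiles. As long as some $t\in A$ violates property 2 for some $i$, delete $t$ and charge the deletion to its $i$-line. That line now has no point of $A$ at which $i$ is served, so it is never charged again. There are $n|\Sigma|^{n-1}=|\Sigma|^n/n^3$ lines, so $A$ stays nonempty. ∎

Fix $h$ and $A$. Join two points of $A$ by an *$i$-edge* if they lie on one $i$-line and $i$ is served at both. For $U\subseteq[n]$, the *$U$-component* $C_U(t)$ is the set of points reachable from $t$ by $i$-edges with $i\in U$.

**Lemma 2.** *(a) If $U$ contains a bucket, every $U$-component has at least $2^b$ points. (b) On a $U$-component, the map $t\mapsto\tau_U(z(t))$ is injective, and the claimed symbols outside $U$ are constant.*

*Proof.* (a) By Lemma 1, each point of the component has neighbors in it in at least $b$ directions. Any nonempty set with this property has at least $2^b$ points, by induction on $b$. For the inductive step, pick a coordinate that takes two values on the set. The two corresponding slices each have the property with $b-1$.

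(b) Along an $i$-edge, the claimed symbols of the other players do not change, by (S2). The claimed symbol of $i$ is correct at both ends, by (S1). So $\tau(z(t))\oplus t$ is constant on the component. Its points differ only on $U$, and both claims follow. ∎

We know nothing else about the shape of these components. However, because the blocks are arithmetic progressions of buckets, there is a frame in which adding the directions of $B_0$ does not enlarge them much.

**Lemma 3.** *There is a frame $(h,c,\ell)$ in which at least $3/4$ of the points $t\in A$ satisfy*
$$|C_{B_j}(t)|\ge|C_{B_0\cup B_j}(t)|^{3/4}\quad\text{for all }j\in[\nu].\tag{3}$$

*Proof.* For $U$ containing a bucket, define
$$\varphi_t(U)=\log_{4/3}\log|C_U(t)|.$$
This is nondecreasing in $U$ and lies in $[0,\log_{4/3}\Lambda]$. Let $\Phi_j(\ell)$ be the average of $\varphi_t(h^{-1}\{c+d_j,\dots,c+\ell d_j\})$ over $t\in A$ and $c\in\mathbb Z_P$.

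The set $B_0\cup B_j$ is the progression of length $\ell+1$ obtained by replacing $c$ with $c-d_j$. Averaging over $t$, $c$ and $\ell\in[M]$ therefore gives a telescoping sum:
$$\mathbb E\sum_{j=1}^\nu\big(\varphi_t(B_0\cup B_j)-\varphi_t(B_j)\big)=\frac1M\sum_{j=1}^\nu\big(\Phi_j(M+1)-\Phi_j(1)\big)\le\frac14 .$$
Fix $c$ and $\ell$ for which the average over $t$ is at most $1/4$. Every summand on the left is nonnegative. By Markov's inequality, at least $3/4$ of the points have all summands at most $1$, which is (3). ∎

We work in this frame from now on. Fix $j\in[\nu]$ and a $(B_0\cup B_j)$-component $C$. It splits into $B_j$-components. Call one of these *large* if it has at least $|C|^{3/4}$ points, so that at most $|C|^{1/4}$ are large.

By (S2), the polynomials $f_{1,j},\dots,f_{Q,j}$ are constant on each $B_j$-component. Let $\mathcal L_j(C)$ be the set of those that occur on large ones. Let $Z_j(C)$ be the set of field elements at which two distinct members of $\mathcal L_j(C)$ agree. Distinct linear polynomials agree at most once, so
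$$|\mathcal L_j(C)|\le Q|C|^{1/4},\qquad |Z_j(C)|\le Q^2|C|^{1/2}.$$

By Lemma 2(b), $\xi_j$ takes each value at most once on a $B_j$-component. Hence at most $Q^2|C|^{3/4}$ points of $C$ lie in a large component and have $\xi_j\in Z_j(C)$. By Lemma 2(a), these points form a fraction of $C$ that is at most
$$Q^22^{-b/4}\le\frac1{4\nu}.$$

Call $t\in A$ *clean* if it satisfies (3) and has $\xi_j\notin Z_j(C_{B_0\cup B_j}(t))$ for every $j$. By Lemma 3 and a union bound, at least half of $A$ is clean. So some $B_0$-component $C_0$ contains at least $2^{b-1}\ge2^{2\kappa}$ clean points. On $C_0$, the elements $o,\xi_1,\dots,\xi_\nu$ are constant and the strings $r$ are distinct.

**Lemma 4.** *The answers recorded at the clean points of $C_0$ agree with a single oracle.*

*Proof.* Let $t,t'\in C_0$ be clean, possibly equal. Suppose a query at $t$ and a query at $t'$ ask for the same location $y$. Let $f_1,\dots,f_\nu$ and $f'_1,\dots,f'_\nu$ be their polynomials.

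For each $j$, the two points lie in the same $(B_0\cup B_j)$-component $C$, and both $f_j$ and $f'_j$ belong to $\mathcal L_j(C)$. Since $\xi_j\notin Z_j(C)$,
$$f_j(\xi_j)=f_j'(\xi_j)\ \Longrightarrow\ f_j=f_j'.$$
The premise holds for $j=\nu$, since both sides equal $o$. If $f_j=f'_j$ and $j>1$, then evaluating at $y_j$ and using (2) gives the premise for $j-1$. Thus $f_1=f'_1$, and the answers $f_1(y_1)$ and $f'_1(y_1)$ coincide. ∎

All recorded runs accept, so $V^*$ accepts this oracle on at least $2^{2\kappa}$ strings. By (1), $x\in L$. This proves Theorem 1. ∎

## 4 A tight bound for general valuations

**Theorem 2.** *Let $K=\lfloor\frac12\log n\rfloor$. For $n$ independent bidders with general valuations, it is NEXP-hard to distinguish between the following cases.*

- *Some auction maximizes welfare at every profile and has $\mathrm{SW}=n(K+1)$ and $\mathrm{Rev}=n(K+1)/2$.*
- *Every auction has $\mathrm{Rev}\le12n$.*

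*In particular, it is NEXP-hard to approximate $\mathrm{OPT}_0$ within $\frac1{50}\log n$.*

*Proof.* Take the game of Theorem 1 with $\delta=1/4$, and the code of Fact 3 with $\gamma=1/K$. We may assume that $n$ is large. Bundles will encode labels. A menu that offers many different views will let almost every type take a cheap option meant for another type, and this will enforce (S2).

**Items.** There is an item $(i,j,\ell)$ for each ordered pair of distinct bidders and each $\ell\in[m]$. Bidder $i$'s *encoding* of a label $z$ is
$$S_i(z)=\{(i,j,\ell):j\ne i,\ z_\ell=1\}\cup\{(j,i,\ell):j\neq i,\ z_\ell=0\}.$$
For $i\ne j$, the sets $S_i(z)$ and $S_j(z')$ are disjoint exactly when $z=z'$. There is also a separate *tag* item for each type of each bidder.

A bundle is *proper* for $i$ if it contains exactly one of her encodings and the encoded label is valid. It is *greedy* if it contains at least two of her encodings. If one bidder holds a greedy bundle, no other bidder holds any of her own encodings.

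**Types.** A type is a tuple $(a,k,e,\sigma)$ with independent components. The symbol $a\in\Sigma$, the position $e\in[N]$ and the bit $\sigma$ are uniform. The scale $k\in[K]$ has $\Pr[k\ge j]=2^{1-j}$ for $j\in[K]$. Thus
$$\mathbb E\,2^k=K+1,\qquad p\cdot\Pr[2^k\ge p]\le2\quad\text{for all }p\ge0.\tag{4}$$
A view $w$ *matches* the type if $E(w)_e=\sigma$.

The type values a proper bundle with label $z$ at $2^k$ if either of the following holds:

- $w_i(z)$ matches the type; or
- $\tau_i(z)=a$ and the bundle contains the type's tag.

It values all greedy bundles at one number in $[2^K,2^{K+1}]$. We choose this number differently for each type, so that types are distinct valuations. All other bundles are worth zero. These valuations are monotone and have polynomial-size circuits.

**Completeness.** Take a strategy of value $n$, and let $t$ be the profile of reported symbols. Give bidder $i$ the set $S_i(z(t))$ and the tag of her reported type. Charge her nothing if $w_i(z(t))$ matches that type, and $2^k$ otherwise.

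By (S2), all options in her menu have the same view. If it matches her type, she gets value $2^k$ for free. If not, only her own option has any value to her. So the auction is IC and IR.

A fixed view matches with probability $1/2$, independently of $k$, which gives the stated welfare and revenue. Every bidder gets the highest value that a non-greedy bundle can give her, and an allocation with a greedy bundle has welfare at most $2^{K+1}\le2n$. So the auction maximizes welfare.

**Soundness.** Suppose the game has value at most $n^{1/4}$, and consider any auction. Greedy bundles bring in at most $2^{K+1}\le n$ in total. All other revenue comes from proper bundles.

Fix bidder $i$ and the other reports. The *price of a view* is the lowest price of a proper bundle with that view in her menu. Order the views in the menu by price, breaking ties by a fixed rule. Call the first $K$ of them *cheap*, or all of them if there are fewer. A type that pays a positive amount for a proper bundle, with label $z$ and view $w$, falls under at least one of three cases.

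*Case 1: $w$ matches the type.* By IC, the type pays the lowest price of a matching view. That price depends only on $(e,\sigma)$, and it is at most $2^k$ by IR. By (4), this case contributes at most $2$ to the bidder's expected payment.

*Case 2: $w$ is not cheap.* Let $w^1,\dots,w^K$ be the cheap views, and let $p^*$ be the price of $w^K$. The type pays at least $p^*$. If some cheap view matches it, then by IC it pays exactly $p^*$. By (4), such types contribute at most $2$.

For the remaining types, let $Y=\sum_{l=1}^K(-1)^{E(w^l)_e+\sigma}$. The distance of the code gives
$$\mathbb E\,Y^2\le K+K^2\cdot\frac2K=3K.$$
If no cheap view matches, then $Y=-K$. This event has probability at most $3/K$ and is independent of $k$. So these types contribute at most $3(K+1)/K\le6$.

*Case 3: $w$ is cheap and $\tau_i(z)=a$.* We bound this case for all bidders together. Fix $l\in[K]$ and the components $(k,e,\sigma)$ of every bidder. At the symbol profile $t$, serve the bidders who are in Case 3 with their $l$-th cheap view. Their bundles are disjoint, so they hold the same valid label. Rule (S1) holds by the definition of the case. Rule (S2) holds because a bidder's $l$-th cheap view does not depend on her own report.

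This is a strategy, so it serves at most $n^{1/4}$ bidders on average. Summing over $l$, Case 3 contributes at most $Kn^{1/4}2^K\le n$ in total.

Altogether, $\mathrm{Rev}\le n+(2+2+6)n+n=12n$. The ratio between the two cases of the theorem is $(K+1)/24>\frac1{48}\log n$. ∎

## 5 The case of additive bidders

**Theorem 3.** *For every rational $\lambda\ge0$ there is $\epsilon>0$ such that approximating $\mathrm{OPT}_\lambda$ within $1+\epsilon$ is NEXP-hard for independent additive bidders. This holds even if every type values the set of all items at no more than $5/4$.*

An additive valuation cannot check that a label is valid. We therefore split the check into clauses and add a type for each clause. When a bundle on the menu violates a clause, the corresponding type can buy that bundle below her value, and the seller loses revenue.

### 5.1 The construction

Take the game of Theorem 1 with $\delta=1/2$. Let $\beta>0$ be a small rational constant, to be fixed in terms of $\rho$ and $\lambda$. In this section, $O(\cdot)$ hides constants that depend only on $\lambda$. Take a code $E$ of relative distance at least $1/3$ and length $N\ge4/\beta$.

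**Variables.** For bidder $i$, apply Fact 4 to a circuit that accepts exactly the triples
$$(Z,W,T)=\big(E(z),\ E(w_i(z)),\ E(\tau_i(z))\big),\qquad z\text{ valid}.$$
The circuit has polynomial size because $E$ is linear. Her variables are those of the resulting formula, together with a *copy* $Z^j\in\{0,1\}^N$ for each $j\ne i$.

**Items.** Each bidder has one item called her *ticket*. Each of her variables $y$ has two *literal* items, $[y=0]$ and $[y=1]$. Bidder $i$'s literal $[Z^j_\ell=\sigma]$ is the same item as bidder $j$'s literal $[Z^i_\ell=1-\sigma]$. No other items are shared.

**Weights.** Bidder $i$ has two kinds of *forbidden sets*:

- for each clause, the at most three literals that together falsify it, with equal weights summing to $1$;
- for each $j\ne i$, $\ell\in[N]$ and bit $\sigma$, the set $\{[Z_\ell=\sigma],[Z^j_\ell=1-\sigma]\}$, with weight $1/((n-1)N)$.

Let $\omega_y$ be the total weight of the forbidden sets that mention $y$, plus $2/N$ if $y$ belongs to $W$ or $T$. Then $\Omega_i:=\sum_y\omega_y\le3+4+4=11$.

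Her *tests* are the following sets of items:

- the forbidden sets, with their weights;
- the pairs $\{[y=0],[y=1]\}$, with weight $2\omega_y$;
- the singletons $\{[W_\ell=\sigma]\}$, with weight $1/N$.

Their total weight is at most $3+22+2=27$.

**Types.** Each test $X$ gives a *test type*, which spreads a value of $5/4$ equally over the items of $X$. Its probability is $4\beta$ times the weight of $X$, and identical types are merged. The total probability $\eta_i$ of the test types is at most $108\beta$.

The remaining probability is divided equally among the *main types* $a\in\Sigma$. Type $a$ values her ticket at $1$ and each literal of a variable $y$ at $\beta\omega_y/(1+\lambda)$. She has an additional value of $\beta/((1+\lambda)N)$ for each literal $[T_\ell=E(a)_\ell]$. Her total value is at most $1+23\beta$. All unspecified values are zero.

Finally, set
$$V_i=(1+\lambda)(1+\eta_i/4)+\beta\Omega_i,\qquad V=\sum_iV_i.$$

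### 5.2 The analysis

**Lemma 5.** *If the game has value $n$, then $\mathrm{OPT}_\lambda\ge V-O(\beta^2n)$.*

*Proof.* Take a strategy of value $n$, and treat a bidder who reports a test type as having a fixed default symbol. Fix bidder $i$ and the other reports, with symbols $t_{-i}$. Let $D$ be the set of her items that lie in a test reported by another bidder. It consists of at most $2(n-1)$ literals of copies. Its value to a main type is therefore at most $4\beta/((1+\lambda)N)\le\beta^2/(1+\lambda)$.

For each $a\in\Sigma$, extend the triple of the label $z(a,t_{-i})$ to a satisfying assignment, and set all copies equal to $Z$. Let $S_a$ consist of the ticket and the true literals outside $D$. Put
$$p=1+\frac{\beta(\Omega_i+1)-\beta^2}{1+\lambda}.$$
The menu offers each $S_a$ at price $p$, and the empty bundle for free. It also offers each test $X$ disjoint from $D$. The price of $X$ is $p$ if $X$ is contained in some $S_a$, and $5/4$ otherwise.

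Main type $a$ values $S_a$ at $p$ or more. By the distance of the code, she values any other $S_{a'}$ at no more than $1+\beta(\Omega_i+2/3)/(1+\lambda)<p$. She values each test below $1$. So she takes $S_a$.

Test type $X$ values any bundle that misses an item of $X$ at no more than $5/6$, which is below every nonzero price. If $X$ meets $D$, she therefore takes nothing. Otherwise $X$ is a cheapest offered bundle containing $X$, and we assign it to her.

The allocation is feasible. Bidders with main types hold the same label, so their bundles are disjoint. A bidder with a test type takes only items that were removed from the other menus.

It remains to compute payment plus $\lambda$ times value. A main type contributes at least $(1+\lambda)p$. A test type that receives her test contributes $\frac54(1+\lambda)$, less a discount of at most $1/4$ if her price is $p$.

By (S2), $W$ is the same for all $a$. So the only discounted tests are the $N$ true singletons, which have total weight $1$ and cost at most $\beta$ in expectation. A test shares items with at most one other bidder, so bidder $i$ draws a test that meets $D$ with probability $O(\beta^2)$. Her expected contribution is therefore at least $V_i-O(\beta^2)$. ∎

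For the converse, take any auction, and fix bidder $i$ and the other reports. Let $S_a$ now denote the bundle that main type $a$ receives. Call a test *covered* if it is contained in some $S_a$, and let $\mathrm{cov}$ be the total weight of the covered tests. Let $c_y(a)\in\{0,1,2\}$ count the literals of $y$ in $S_a$. Define
$$\mathrm{gain}(a)=\sum_y\omega_yc_y(a)+\frac1N\#\{\ell:[T_\ell=E(a)_\ell]\in S_a\},\qquad \mathrm{loss}(a)=\Omega_i+\mathrm{cov}-\mathrm{gain}(a).$$

By IR, main type $a$ contributes at most $1+\lambda+\beta\,\mathrm{gain}(a)$ to the objective. A test type contributes at most $\frac54(1+\lambda)$ minus her utility. If her test is covered, she can imitate a main type, so her utility is at least $1/4-23\beta$. Hence the expected contribution of this menu is at most
$$V_i-\beta\,\mathbb E_a\,\mathrm{loss}(a)+O(\beta^2).\tag{5}$$

Call $y$ *assigned* at $a$ if $c_y(a)=1$, and give it the value of its literal in $S_a$. Give unassigned variables the value $0$. This defines strings $Z(a)$, $W(a)$ and $T(a)$. A forbidden set is *hit* at $a$ if it is contained in $S_a$ or mentions an unassigned variable. Let $\Delta$ denote relative Hamming distance.

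**Lemma 6.** *There is a string $W^*$, depending only on $i$ and the other reports, such that for every $a$,*
$$\mathrm{loss}(a)\ \ge\ (\text{weight of the forbidden sets hit at }a)+\Delta(T(a),E(a))+\Delta(W(a),W^*).$$

*Proof.* Let $u_\ell\in\{0,1,2\}$ count the covered singletons of $W_\ell$. If $u_\ell=1$, let $W^*_\ell$ be the covered value, and otherwise let it be $0$. Regrouping the definition gives
$$\begin{aligned}\mathrm{loss}(a)={}&\sum_y\omega_y\big(1-c_y(a)+2\cdot\mathbf 1[\text{the pair of }y\text{ is covered}]\big)\\&+(\text{weight of the covered forbidden sets})\\&+\frac1N\#\{\ell:[T_\ell=E(a)_\ell]\notin S_a\}+\frac1N\sum_\ell(u_\ell-1).\end{aligned}$$
Each term of the first sum is nonnegative, and is at least $\omega_y$ when $y$ is unassigned. So the first two lines pay for every hit set, and they leave $2/N$ for each unassigned variable of $W$ or $T$.

If $T_\ell(a)\ne E(a)_\ell$, then $T_\ell$ is unassigned or the literal $[T_\ell=E(a)_\ell]$ is missing. This pays for $\Delta(T(a),E(a))$.

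Position $\ell$ of $W$ contributes $(2\cdot\mathbf 1[W_\ell\text{ is unassigned}]+u_\ell-1)/N$. This is at least $1/N$ unless $W_\ell$ is assigned and $u_\ell=1$. In that case it is zero, and $W_\ell(a)=W^*_\ell$. ∎

**Lemma 7.** *Let $\beta$ be small enough. If $\mathrm{OPT}_\lambda\ge V-\beta\rho n/8$, then the game has value at least $3n/10$.*

*Proof.* Take an optimal auction. By (5), the expected losses of all bidders sum to at most $\rho n/8+O(\beta n)\le\rho n/4$. By Lemma 6, losses are nonnegative.

Call a bidder *accurate* at a profile if she has a main type whose loss is below $\rho$. On average, at most $n/4$ bidders have a main type with loss at least $\rho$, and at most $108\beta n\le n/4$ have a test type. So the number $g$ of accurate bidders satisfies $\mathbb E\,g\ge n/2$.

*Decoding a label.* Let $i$ be accurate, with type $a$. The forbidden set of every violated clause is hit, so less than a $\rho$ fraction of the clauses are violated. By Fact 4, there is a valid label $z^i$ whose triple differs from $(Z(a),W(a),T(a))$ in at most $N/10$ positions. Lemma 6 then gives
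$$\Delta\big(E(\tau_i(z^i)),E(a)\big)<\tfrac16,\qquad\Delta\big(E(w_i(z^i)),W^*\big)<\tfrac16 .$$
The code has relative distance at least $1/3$. Therefore
$$\tau_i(z^i)=a,\quad\text{and}\quad w_i(z^i)\text{ is determined by the other bidders' reports.}\tag{6}$$

*Agreement between bidders.* Say that an accurate bidder $i$ *trusts* $j$ if, for all but at most $N/100$ positions $\ell$, her variables $Z_\ell$ and $Z^j_\ell$ are assigned and equal. Each pair $(j,\ell)$ for which this fails gives a hit set of weight $1/((n-1)N)$. So $i$ fails to trust at most $100\rho n\le n/10$ bidders.

If $i$'s variable $Z^j_\ell$ and $j$'s variable $Z^i_\ell$ are both assigned, they are equal, because the two bundles are disjoint. So if two accurate bidders trust each other, then
$$\Delta(E(z^i),E(z^j))\le2\left(\tfrac1{10}+\tfrac1{100}\right)<\tfrac13,$$
and hence $z^i=z^j$. At most $gn/10$ pairs of accurate bidders lack mutual trust. If $g>0$, some accurate bidder lies in at most $n/5$ such pairs, so at least $g-n/5$ accurate bidders share one label.

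*The strategy.* Generate each bidder's type by drawing a uniform symbol and, independently, deciding whether to replace it by a test, and by which one. Fix these decisions so that $\mathbb E\,g\ge n/2$ still holds. At each symbol profile, serve a largest group of accurate bidders with a common label. By (6), this obeys (S1) and (S2). On average it serves at least $n/2-n/5$ players. ∎

*Proof of Theorem 3.* Choose $\beta$ so that Lemma 7 applies and the error in Lemma 5 is at most $\beta\rho n/16$. If $x\in L$, then $\mathrm{OPT}_\lambda\ge V-\beta\rho n/16$. If $x\notin L$, the game has value at most $\sqrt n<3n/10$, so $\mathrm{OPT}_\lambda<V-\beta\rho n/8$. Since $V\le2(1+\lambda)n$, the ratio of these bounds exceeds $1+2\epsilon$ for $\epsilon=\beta\rho/(64(1+\lambda))$. ∎

## 6 Running time and description size

**Corollary 1.** *Consider either of the approximation problems in Theorems 2 and 3.*

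1. *For some $c>0$, no deterministic algorithm solves it in time $O(2^{S^c})$ on inputs of size $S$.*
2. *If every instance has an auction within the stated factor of optimal that is computed by a circuit of size $\mathrm{poly}(S)$, then $\mathrm{NEXP}=\mathrm{MA}$.*

*Proof.* By the time hierarchy theorem, some language in EXP cannot be decided in time $O(2^{|x|})$. The reduction from this language has polynomial size, which gives part 1.

For part 2, Merlin sends a circuit that maps profiles to outcomes, and Arthur repairs it as follows. Fix a bidder and the other reports. She keeps her outcomes if the circuit's allocation is feasible for each of her reports, her payments are nonnegative, and her IC and IR constraints hold. Otherwise she gets nothing and pays nothing, whatever she reports.

The repaired map is always an auction, and it equals the original map if that was an auction. It can be evaluated in polynomial time because the type lists are explicit. In both reductions, the objective at each profile is polynomially bounded, and a gap of $\Omega(n)$ remains after losing the stated factor. So Arthur can distinguish the two cases by sampling profiles. ∎

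## 7 Open Questions

Theorem 3 gives only a small constant. Is every constant factor NEXP-hard for additive bidders, or does an NP oracle suffice for some constant? Our bidders also rely on large bundles to carry long labels. A unit-demand or single-minded bidder has only polynomially many relevant bundles, so treating these classes would seem to require a version of Theorem 1 with views of logarithmic length. Finally, how few items suffice for a constant gap?

## Appendix A. Proof of Proposition 1

Let $H_i$ be bidder $i$'s value for the set of all items. Choose $T\ge0$ with
$$\Pr[\max_iH_i>T]\le\tfrac12\le\Pr[\max_iH_i\ge T].$$
Call bidder $i$ *low* if $H_i\le T$. Let $R_i$ be the maximum of $\mathbb E[p\cdot\mathbf 1[p>T]]$ over auctions for bidder $i$ alone, where $p$ is her payment. Such an auction has polynomial size, so an NP oracle suffices to find $R_i$ and a menu that attains it.

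For $f\ge0$, let $W_f$ be the maximum of $\sum_{i\in I}(v_i(S_i)-f)$ over sets $I$ of winners and disjoint bundles $S_i$. Put $Y=\mathbb E[W_0\cdot\mathbf 1[\text{all bidders are low}]]$.

**An upper bound.** Split the revenue of any auction into three parts.

- Payments above $T$ contribute at most $\sum_iR_i$, by independence.
- The other payments of bidders who are not low contribute at most $T\sum_i\Pr[H_i>T]\le T\ln2$.
- Payments of low bidders contribute at most the expected optimal welfare of the low bidders.

To bound the third part, redraw every bidder who is not low, conditioned on being low. This can only increase the optimal welfare of the low bidders. So the third part is at most $\mathbb E[W_0\mid\text{all bidders are low}]\le2Y$. Hence
$$\mathrm{OPT}_0\le U:=\sum_iR_i+T+2Y.$$

**The auctions.** Let $J=\lceil\log n\rceil$, and let $B$ be the best revenue among the following.

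1. Delete the options priced at most $T$ from the menus that attain the $R_i$. Offer these menus in turn, and stop at the first purchase. Low bidders do not buy, so the revenue is at least $\frac12\sum_iR_i$.
2. Offer the set of all items to the bidders in turn at price $T$. The revenue is at least $T/2$.
3. For $f=T/2^k$ with $k\in[J]$, choose an allocation that attains $W_f$. Charge each winner $v_i(S_i)-(W_f-W_f^{-i})$, where $W_f^{-i}$ is the optimum without her. This is VCG with a cost of $f$ per winner, so it is IC and IR, and every winner pays at least $f$.

In the third auction, the revenue at each profile is at least $f$ times the number of winners, which is at least $W_f-W_{2f}$. Also $W_0\le W_{T/2^J}+T$, and $W_T=0$ when all bidders are low. Summing over $k$ gives $Y\le T+JB$. Therefore
$$B\le\mathrm{OPT}_0\le U\le(2J+8)B.$$

Each of these auctions runs in polynomial time with an NP oracle. Finally, $W_0\le nT$ when all bidders are low. Polynomially many samples, evaluated with the oracle, thus estimate $Y$ within $T/10$ with high probability, and hence $U$ within a constant factor. ∎
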